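\documentclass{article}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\trunc}[1]{\left\|#1\right\|}
\newcommand{\I}{\mathbb{I}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Et}{\widetilde{\mathcal{E}}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\pca}{\mathcal{A}}
\newcommand{\univ}{\mathcal{U}}
\newcommand{\ush}{\mathcal{U}^{\mathrm{sh}}}
\newcommand{\Asm}{\mathbf{Asm}}
\newcommand{\RT}{\mathbf{RT}}
\newcommand{\Cov}{\mathsf{Cov}}
\newcommand{\supp}{\mathsf{supp}}
\newcommand{\const}{\mathsf{const}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\loc}{\mathcal{L}}
\newcommand{\sh}{{\bigcirc}}
\newcommand{\id}{\mathrm{id}}

\title{On Church's Thesis and the Effective Topos\\ in Cubical Assemblies}
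\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
  We show that cubical assemblies contain a model of univalent type
  theory with pushouts whose sets form the effective topos. Hence
  Church's thesis and all the other statements of higher order
  arithmetic true in that topos are simultaneously consistent with
  univalence.

  We show that the model also satisfies propositional resizing,
  dependent choice and Whitehead's principle, and that it has a
  univalent universe which is closed under pushouts and is
  impredicative up to equivalence.
\end{abstract}

\section{Introduction}

Recursive constructive mathematics is built on the assumption that
every function on the natural numbers is given by an algorithm. This
assumption, Church's thesis, is rarely used alone. It usually comes
with Markov's principle, with countable or dependent choice, and with
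an extension to partial functions. All of these hold in Hyland's
effective topos \cite{hyland,vanoosten}, which also has power sets and
a small category of sets closed under large products. It is natural to
ask how much of this is compatible with the univalence axiom.

In univalent type theory Church's thesis is expressed by the type
\[
  \prod_{f : \N \to \N}\trunc{\sum_{e : \N}\prod_{x : \N}\sum_{z : \N}
  T(e,x,z) \times U(z) = f(x)},
\]
where \(T\) and \(U\) are Kleene's predicate and output function. Swan
and Uemura \cite{su} proved it consistent with univalence and Markov's
principle. They nullify, in Uemura's cubical assemblies \cite{uemura},
a family of propositions chosen to force the axiom. They left open
countable choice, the extended thesis, further higher inductive types,
and the problem of finding a natural model which is not tailored to a
list of axioms and whose sets are the effective topos. Swan later
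dealt with the extended thesis and with resizing for
\(\neg\neg\)-stable propositions \cite{swannegneg}. He also showed
that countable choice can fail in cubical models \cite{swanchoice}.

The effective topos has been recovered in several higher structures of
bounded dimension. Van den Berg \cite{vandenberg} constructed path
categories with impredicative univalent universes of propositions and
of sets, satisfying resizing. Awodey and Emmenegger \cite{ae} gave an
effective \(2\)-topos. The closest results are the effective
\(\infty\)-topos of Anel, Awodey and Barton \cite{aab} and Maruyama's
realizability \(\infty\)-toposes \cite{maruyama1,maruyama2}. In these
\(\infty\)-categories each object is \(n\)-truncated for some \(n\),
so they have no universe containing \(\N\) and closed under pushouts.
Cubical assemblies have no such bound and do have an impredicative
univalent universe, but resizing fails for it \cite{uemura} and
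Church's thesis is false \cite{su}.

We construct a single strict model with none of these restrictions
(Theorem~\ref{thm:main}). For every nontrivial partial combinatory
algebra it has univalent universes closed under pushouts, and its sets
are the realizability topos. It satisfies resizing, the presentation
axiom, dependent choice and Whitehead's principle. It has a univalent
universe that contains all spheres and, up to equivalence, all
propositions and all products of its members. The model depends on no
choice of axioms: its reflection contracts precisely the types that
are weakly contractible in the logic of assemblies
(Corollary~\ref{cor:canonical}).

We combine two modalities. The first is a nullification as in
\cite{su}, taken at one universal family of covers. The second forgets
degeneracies. The idea of using such a modality to obtain choice
principles and Whitehead's principle in a cubical model is due to
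Sattler, who announced a constructive model of \(\infty\)-groupoids in
\cite{sattler}; see also \cite{chs}. We give a self-contained version,
which becomes short when the cube category is taken to be the category
of nonempty finite sets. Our proof that it is a modality follows the
treatment of descent data operations by Coquand, Ruch and Sattler
\cite{crs}. The main new steps are that the two modalities are
compatible (Lemma~\ref{lem:Dnull}), that together they detect
contractibility locally (Theorem~\ref{thm:local}), and that the higher
analogues of the discrete objects of Hyland, Robinson and Rosolini
\cite{hrr} are small (Proposition~\ref{prop:small}).

\section{Cubical Assemblies}

We work in ZFC with Grothendieck universes \(V_0 \in V_1 \in \dots\),
and consider only sets that belong to some \(V_i\). Fix a partial
combinatory algebra \(\pca \in V_0\) with more than one element.

\subsection{Assemblies}

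An \emph{assembly} \(Z\) is a set with a nonempty set
\(E(z) \subseteq \pca\) of realizers for each element. It is
\emph{partitioned} if every \(E(z)\) is a singleton. Each assembly,
and fibrewise each family of assemblies, is covered by the partitioned
assembly of pairs \((z,r)\) with \(r \in E(z)\), where \((z,r)\) is
realized by \(r\). The category \(\Asm\) models extensional type
theory with propositional truncation, finite colimits, \(W\)-types and
universes. We use the following standard facts \cite{vanoosten}.
\begin{itemize}
\item[(A1)] For a family \(P(z)\) of partitioned assemblies, the axiom
  of choice over \(P(z)\) holds in the logic of \(\Asm\), uniformly in
  \(z\). Partitioned assemblies, and in particular \(1\), are
  projective.
\item[(A2)] Dependent choice holds in the logic of \(\Asm\).
\item[(A3)] The realizability topos \(\RT(\pca)\) is the exact
  completion of the finitely complete category of partitioned
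  assemblies \cite{rr}.
\end{itemize}

\subsection{The Orton-Pitts Model}

Let \(\Box\) be the category whose objects are the sets
\([k] = \{0,\dots,k\}\) and whose morphisms are \emph{all} functions,
regarded as an internal category in \(\Asm\). We identify each
nonempty finite linear order with an object of \(\Box\). Let \(\E\) be
the model of extensional type theory given by internal presheaves on
\(\Box\). Restriction along \(f\) is written \(x \mapsto xf\). The
interval is \(\I = \y[1]\), with minimum and maximum as connections,
and the cofibrant propositions are the decidable sieves. A decidable
sieve on \(c\) amounts to a downward closed set of nonempty subsets of
\(c\). We write \(\partial c\) for the sieve of non-surjective maps.

A \emph{fibration} is a type \(X\) over a context \(\Gamma\) of \(\E\)
with a composition structure. Such a structure takes a map
\(\Xi \times \I \to \Gamma\), a cofibrant subobject
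\(\varphi \subseteq \Xi\), an endpoint \(e\), and a section of \(X\)
over \((\varphi \times \I) \cup (\Xi \times \{e\})\). It returns a
section over \(\Xi \times \{1-e\}\) that agrees with the given one on
\(\varphi\), naturally in \(\Xi\).

\begin{theorem}[\cite{op,lops,chm,uemura,su}]
  \label{thm:base}
  Fibrations form a model \(\Et\) of type theory with dependent
  products and sums, identity types equivalent to path types, finite
  coproducts, natural numbers, propositional truncation, and homotopy
  pushouts that compute judgmentally on point constructors. It has
  univalent universes \(\univ_i\) classifying the \(V_i\)-small
  fibrations and closed under these operations. For every family
  \(a : A \vdash B(a)\) in \(\univ_0\) it has a nullification operator
  that is stable under reindexing and preserves each \(\univ_i\).
\end{theorem}

This is the construction of \cite[Sections 3 and 5.1]{su}, which
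applies to any model satisfying Assumption 3.1 there. The cube
category of that paper is different, but the verification of the
assumption only needs an internal category with finite products and
decidable equality of morphisms, and an interval object with
connections and disjoint endpoints. Our \(\Box\) has these. Homotopy
pushouts are those of \cite[Section 2.3]{chm}. Their underlying
initial algebra is the local fibrant replacement of the strict double
mapping cylinder, just as for suspensions in \cite[Section 3.1]{su}.

In type theoretic formulas about fibrations, \(x = y\) denotes the
path type. Equations between elements of presheaves are strict.

The constant presheaf functor \(\Delta\) is left adjoint to the
functor of \emph{vertices} \(\Gamma \mapsto \Gamma_0 = \Gamma([0])\).
Thus sections of \(X\) over \(\Delta Z\) are the same as sections of
\(X_0\) over \(Z\), and the vertices of \(\prod_{p : \Delta P}Y(p)\)
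form the assembly \(\prod_{p : P}Y(p)_0\). Paths in \(\Delta Z\) are
constant, so every family of assemblies gives a fibration. For the
same reason we have the following, by composing pointwise.
\begin{itemize}
\item[(C)] Let \(S\) be any type over \(\Delta Z\), let \(\Gamma\) be
  a context over \(\Delta Z\), and let \(Y\) be a fibration over
  \(\Gamma.S\). Then \(\prod_S Y\) is a fibration over \(\Gamma\).
\end{itemize}

\subsection{Weakly Contractible Types}

The \emph{support} \(\supp X\) of a type is its propositional
truncation in the extensional model \(\E\). Its fibre at
\(\gamma \in \Gamma(c)\) is \(\{\ast\}\), realized by the realizers of
all elements of \(X(c,\gamma)\), when there are such elements, and is
empty otherwise. In particular it is always \(V_0\)-small. A
\emph{strict proposition} is a fibration whose fibres have at most one
element.

\begin{lemma}
  \label{lem:supp}
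  Let \(X\) be a fibration over \(\Gamma\). Then \(\supp X\) is a
  strict proposition. It has a section if and only if
  \(X_0 \to \Gamma_0\) is surjective in the logic of \(\Asm\).
\end{lemma}
\begin{proof}
  Transport in \(X\) induces transport in \(\supp X\), and the side
  conditions for composition hold automatically. Define
  \begin{equation}
    \label{eq:h}
    h : c \times [1] \to c, \qquad h(v,0) = 0, \quad h(v,1) = v.
  \end{equation}
  For \(\gamma \in \Gamma(c)\), transport along \(\gamma h\) turns an
  element over the initial vertex of \(\gamma\) into an element over
  \(\gamma\). This gives one implication, and the other is immediate.
\end{proof}

\begin{definition}
  For \(X : \univ_i\) we define strict propositions \(C_n(X)\) by
  recursion on \(n : \N\):
  \[
    C_0(X) :\equiv 1, \qquad
    C_{n+1}(X) :\equiv \supp X \times \prod_{x,y : X} C_n(x = y).
  \]
  We call \(X\) \emph{weakly contractible} if \(\prod_n C_n(X)\)
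  holds. We call a type \(X\) over \(\Gamma\) \emph{locally
    extensible} if the following holds in the logic of \(\Asm\): for
  all \(c\) and \(\gamma \in \Gamma(c)\), every section of
  \(\gamma^*X\) over a decidable sieve on \(c\) extends to some
  element of \(X(c,\gamma)\).
\end{definition}

\begin{lemma}
  \label{lem:horn}
  Weakly contractible fibrations are locally extensible.
\end{lemma}
\begin{proof}
  We argue in \(\Asm\). One can add the missing subsets to a sieve one
  at a time, in order of size, so it suffices to treat the sieves
  \(\partial[k]\). Put \(\mathcal V = \sum_{X : \univ_i}\prod_n C_n(X)\).
  We prove by induction on \(k\) that for every
  \(X \in \mathcal V([k])\), every section \(u\) of \(X\) over
  \(\partial[k]\) has an extension. For \(k = 0\) this is \(C_1(X)\).

  Let \(c = [k+1]\) and \(d = \{1,\dots,k+1\}\). Let \(\Lambda\) be
  the sieve of maps into \(c\) that omit some element of \(d\). Then
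  \(\partial c = \Lambda \cup \y d\) and
  \(\Lambda \cap \y d = \partial d\). The map \(h\) of \eqref{eq:h}
  sends \((\Lambda \times \I) \cup (\y c \times \{0\})\) into
  \(\Lambda\). Composition along \(h\) therefore gives
  \(x \in X(c)\) agreeing with \(u\) on \(\Lambda\).

  The type of paths from \(x|_d\) to \(u|_d\) belongs to
  \(\mathcal V(d)\), and constant paths give a section of it over
  \(\partial d\). By induction this extends to a path over \(d\).
  Together with the constant paths over \(\Lambda\) we obtain a path
  from \(x\) to \(u\) over \(\partial c\). Composing it with base
  \(x\) gives an extension of \(u\).
\end{proof}

\section{Semisimplicial Descent}

\subsection{Total Preorders}

Let \(W(c)\) be the finite set of total preorders on \(c\), made into
a presheaf by pulling preorders back. We write \(\leq\) for the usual
order on \(c\). For \(w \in W(c)\), let \(q_w : c \to c/w\) be the
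quotient onto a linear order, and let \(s_w\) choose the least element
of each class.

Call \(\gamma \in \Gamma(c)\) \emph{\(w\)-compatible} if
\(\gamma f = \gamma f'\) whenever \(q_w f = q_w f'\), or equivalently
if \(\gamma = \gamma s_w q_w\). The pairs \((\gamma,w)\) with
\(\gamma\) \(w\)-compatible form a subpresheaf
\(\Phi\Gamma \subseteq \Gamma \times W\). This defines a functor
\(\Phi\) with a natural projection
\(\varepsilon : \Phi\Gamma \to \Gamma\). For a subobject
\(\Gamma' \subseteq \Gamma\) we have
\(\Phi\Gamma' = \varepsilon^{-1}\Gamma'\).

\begin{lemma}
  \label{lem:faces}
  Sections of a type \(X\) over \(\Phi\Gamma\) correspond to families
  \(s(\gamma) \in X(c,(\gamma,\leq))\), indexed by all \(c\) and
  \(\gamma \in \Gamma(c)\), such that
  \(s(\gamma)\delta = s(\gamma\delta)\) for all increasing injections
  \(\delta\).
\end{lemma}
\begin{proof}
  Each \((\gamma,w)\) is uniquely of the form \((\gamma',\leq)q\) with
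  \(q\) surjective: take \(q = q_w\) and \(\gamma' = \gamma s_w\). We
  must send it to \(s(\gamma')q\). To see that this is natural in a
  map \(f\), factor \(qf = \delta q'\) with \(q'\) surjective and
  \(\delta\) an increasing injection. Then
  \(s(\gamma')qf = s(\gamma'\delta)q'\), as required.
\end{proof}

We need two operations on total preorders, both natural in \(c\). The
\emph{lexicographic product} \(w \cdot w'\) compares points by \(w\)
and breaks ties by \(w'\). Here we allow \(w'\) to be a map
\(j : c \to [1]\), regarded as a preorder. The \emph{sum}
\(w_0 \oplus_j w_1\) puts \(j^{-1}(0)\) below \(j^{-1}(1)\) and orders
\(j^{-1}(e)\) by \(w_e\).

\begin{lemma}
  \label{lem:maps}
  We have the following maps, naturally in \(\Gamma\).
  \begin{enumerate}
  \item A map \(\tau : \Phi\Gamma \times \I \to \Phi(\Gamma \times \I)\)
    over \(\Gamma \times \I\). At each endpoint it is \(\Phi\) applied
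    to the corresponding inclusion \(\Gamma \to \Gamma \times \I\).
  \item A homotopy over \(\Gamma\) between the two projections
    \(\Phi\Gamma \times_\Gamma \Phi\Gamma \to \Phi\Gamma\).
  \item A common section of
    \(\varepsilon_{\Phi\Gamma}, \Phi\varepsilon : \Phi\Phi\Gamma \to
    \Phi\Gamma\).
  \end{enumerate}
\end{lemma}
\begin{proof}
  For (1) take \(((\gamma,w),j) \mapsto ((\gamma,j), w \cdot j)\), and
  for (3) take \((\gamma,w) \mapsto ((\gamma,w),w)\).

  For (2) take
  \((\gamma,w_0,w_1,j) \mapsto (\gamma, w_0 \oplus_j w_1)\). We must
  check compatibility. Suppose \(f\) and \(f'\) are pointwise
  equivalent for \(w_0 \oplus_j w_1\), so that \(jf = jf'\). Let
  \(f''\) agree with \(f'\) where \(jf\) is \(0\) and with \(f\)
  elsewhere. Then \(q_{w_0}f = q_{w_0}f''\) and
  \(q_{w_1}f'' = q_{w_1}f'\). Hence
  \(\gamma f = \gamma f'' = \gamma f'\).
\end{proof}

A \emph{boundary problem} for a type \(X\) over \(\Gamma\) is a triple
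\((k,\gamma,u)\), where \(\gamma \in \Gamma([k])\) and \(u\) is a
section of \(\gamma^*X\) over \(\partial[k]\). Boundary problems form
an assembly.

\begin{lemma}
  \label{lem:cells}
  The type \(\varepsilon^*X\) has a section over \(\Phi\Gamma\) in
  each of the following cases.
  \begin{enumerate}
  \item Some map of assemblies assigns an extension to every boundary
    problem.
  \item \(X\) is locally extensible, and \(k \mapsto \Gamma([k])\) is
    isomorphic to a family of partitioned assemblies.
  \end{enumerate}
\end{lemma}
\begin{proof}
  We construct a family as in Lemma~\ref{lem:faces} dimension by
  dimension. Suppose \(s\) is defined below dimension \(k\), and let
  \(\gamma \in \Gamma([k])\). Every non-surjective map into \([k]\)
  factors as \(\delta q\), with \(q\) surjective and \(\delta\) a
  proper increasing injection. The elements \(s(\gamma\delta)q\) form
  a section over \(\partial[k]\), by the calculation in
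  Lemma~\ref{lem:faces}. Any extension of it can serve as
  \(s(\gamma)\).

  In case (1) this is a definition by recursion in \(\Asm\). In case
  (2), (A1) shows that each partial family can be extended by one
  dimension. By (A2) a total family exists, and since \(1\) is
  projective there is a global one.
\end{proof}

\subsection{The Modality}

For a type \(X\) over \(\Phi\Gamma\), define a type
\(\langle X\rangle\) over \(\Gamma\) as follows. An element of
\(\langle X\rangle(c,\gamma)\) is a family
\(u_f \in X(d,(\gamma f,\leq))\), indexed by all maps
\(f : d \to c\), such that \(u_f\delta = u_{f\delta}\) for increasing
injections \(\delta\). Restriction is given by \((ug)_f = u_{gf}\).
This operation commutes strictly with reindexing and preserves
\(V_i\)-smallness. A section of \(\langle X\rangle\) is determined by
its components at identity maps. So by Lemma~\ref{lem:faces}, sections
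of \(\langle X\rangle\) over \(\Gamma\) correspond naturally to
sections of \(X\) over \(\Phi\Gamma\). We call this correspondence
\emph{transposition}.

\begin{lemma}
  If \(X\) is a fibration then so is \(\langle X\rangle\), stably
  under reindexing.
\end{lemma}
\begin{proof}
  Take a composition problem along \(\gamma : \Xi \times \I \to \Gamma\),
  given by a section over
  \(\Xi' = (\varphi \times \I) \cup (\Xi \times \{e\})\). Its
  transpose is a section of \(X\) over
  \(\Phi\Xi' = \varepsilon^{-1}\Xi'\). Pulling back along \(\tau\)
  gives a section over
  \((\varepsilon^{-1}\varphi \times \I) \cup (\Phi\Xi \times \{e\})\).
  This is a composition problem for \(X\) along
  \(\Phi\gamma \circ \tau\). By the description of \(\tau\) at the
  endpoints, the transpose of its solution solves the original
  problem. Each step is natural in \(\Xi\) and \(\Gamma\).
\end{proof}

For a fibration \(X\) over \(\Gamma\) put
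\(DX = \langle\varepsilon^*X\rangle\), and define
\(\eta : X \to DX\) by \((\eta x)_f = xf\). On sections, \(\eta\) is
pullback along \(\varepsilon\). The operation \(D\) acts on maps
componentwise and \(\eta\) is natural. Since this holds in every
context, we have a term \((X \to Y) \to (DX \to DY)\). Hence \(D\)
preserves homotopies and equivalences.

For a fibration \(Y\) over \(\Gamma.X\), let
\(\widetilde{D}Y = \langle\mathrm{ev}^*Y\rangle\), where
\(\mathrm{ev} : \Phi(\Gamma.DX) \to \Gamma.X\) is the transpose of the
generic element of \(DX\). This is a fibration over \(\Gamma.DX\).
Its elements over \((\gamma,u)\) are the families
\(v_f \in Y(d,\gamma f,u_f)\) natural in increasing injections. We
read off
\begin{equation}
  \label{eq:lex}
  D1 \cong 1, \qquad
  D\Bigl(\sum_{x : X}Y(x)\Bigr) \cong \sum_{u : DX}\widetilde{D}Y(u),
  \qquad \widetilde{D}Y(\eta x) \equiv D(Y(x)).
\end{equation}
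We call \(X\) \emph{\(D\)-modal} if \(\eta_X\) is an equivalence.

\begin{proposition}
  \label{prop:D}
  \(D\) is a modality in the sense of \cite{rss}, and
  \((\eta x = \eta y) \simeq D(x = y)\). A fibration \(X\) is
  \(D\)-modal as soon as \(\eta_X\) has a retraction up to homotopy.
\end{proposition}
\begin{proof}
  On sections over any context \(\Theta \to \Gamma\), the maps
  \(\eta_{DX}, D\eta_X : DX \to DDX\) are pullback along
  \(\Phi\varepsilon\) and \(\varepsilon_{\Phi\Theta}\) respectively.
  By Lemma~\ref{lem:maps}(2) and (3), they are homotopic and have a
  retraction.

  If \(p\eta_X \sim \id\), then
  \(\eta_X p = Dp \circ \eta_{DX} \sim Dp \circ D\eta_X \sim \id\).
  This proves the last claim, and shows that \(DX\) is \(D\)-modal.

  Let \(Y\) be \(D\)-modal, with \(p\) inverse to \(\eta_Y\). For
  \(f : X \to Y\) and \(g : DX \to Y\) we have
  \[
    p \circ Df \circ \eta_X = p \eta_Y f \sim f, \qquad
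    p \circ D(g\eta_X) \sim p \circ Dg \circ \eta_{DX} = p\eta_Y g \sim g.
  \]
  So precomposition with \(\eta_X\) is an equivalence
  \((DX \to Y) \to (X \to Y)\). By \eqref{eq:lex}, \(D\)-modal types
  are closed under dependent sums. Hence \(D\) is a modality.

  Finally, \(\sum_{u}\widetilde{D}(x = {-})(u) \cong D(\sum_y x = y)\)
  is contractible, and it has a point over \(\eta x\). Therefore
  \((\eta x = u) \simeq \widetilde{D}(x = {-})(u)\), and we take
  \(u = \eta y\).
\end{proof}

\section{Sheaves}

\subsection{The Universal Cover}

Let \(\Cov\) be the assembly of nonempty subsets \(a \subseteq \pca\),
with \(E(a) = a\). Let \(G(a)\) be the partitioned assembly with
underlying set \(a\) in which each element realizes itself. In the
logic of \(\Asm\) every \(G(a)\) is inhabited. For any assembly \(Z\),
the function \(E : Z \to \Cov\) is tracked by the identity, and the
pullback of \(G\) along it is the partitioned cover of \(Z\).

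For \(a : \Delta\Cov\), let \(R(a) : \univ_0\) be the propositional
truncation of \(\Delta G(a)\) in \(\Et\).

\begin{definition}
  A fibration \(X\) is \emph{null} if \(\const : X \to X^{R(a)}\) is
  an equivalence for all \(a : \Delta\Cov\). It is a \emph{sheaf} if
  it is null and \(D\)-modal.
\end{definition}

We write \(\loc\) for nullification at \(R\). Since \(R\) is a family
of propositions, \(\loc\) is a lex modality \cite[Section 3]{rss}; that
is, its unit satisfies \((\eta x = \eta y) \simeq \loc(x = y)\). Note
also that \(X\) is null as soon as each \(\const\) has a retraction
\(p\) up to homotopy. Indeed, for \(f : R(a) \to X\) and \(r : R(a)\)
we have \(f = \const(f r)\), so \(p f = f r\).

\begin{lemma}
  \label{lem:closure}
  Null types and \(D\)-modal types are each closed under dependent
  sums, path types, homotopy fibres, dependent products over
  fibrations, and the products in \textup{(C)}. Strict propositions
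  and constant families \(\Delta P\) are sheaves.
\end{lemma}
\begin{proof}
  The first four closure properties hold for any modality \cite{rss}.
  For the products in (C), we have
  \((\prod_S Y)^{R(a)} \cong \prod_S Y^{R(a)}\), and the composite
  \(D(\prod_S Y) \to \prod_S DY \to \prod_S Y\) is a retraction of
  \(\eta\) up to homotopy.

  Let \(P\) be a strict proposition. It is null because
  \(\supp R(a)\) holds. A vertex \(u\) of \(DP\) gives a vertex
  \(u_{\id}\) of \(P\). So Lemma~\ref{lem:supp}, in the context
  extended by \(DP\), gives a map \(DP \to P\).

  A constant presheaf \(\Delta Z\) has only constant paths, and
  \(R(a)\) is a proposition with full support, so \(\Delta Z\) is null
  \cite[Section 5.1]{su}. An element \((u_f)\) of \(D\Delta Z\) is a
  constant family, because \(u_f\) equals the component at any vertex
  of \(f\), and any two vertices are joined by an edge. So \(\eta\) is
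  an isomorphism. Constant families are fibres of maps between
  constant presheaves.
\end{proof}

We next introduce an explicit substitute for \(R\). Let \(\check G\)
be the type over \(\Delta\Cov\) with
\(\check G(a)(c) = G(a)^c\). Let \(K(a)(c)\) consist of the pairs
\((g,w)\) with \(w \in W(c)\) and \(g : c \to G(a)\) constant on the
classes of \(w\). For any map \(Z \to \Cov\) we then have
\begin{equation}
  \label{eq:K}
  \Delta Z.K \cong \Phi(\Delta Z.\check G).
\end{equation}
The type \(K\) need not be a fibration, but \(Y^{K(a)}\) is a
fibration whenever \(Y\) is, by (C).

\begin{lemma}
  \label{lem:K}
  There is a map \(K(a) \to R(a)\). If \(Y\) is null, then
  \(\const : Y \to Y^{K(a)}\) is an equivalence.
\end{lemma}
\begin{proof}
  Consider a boundary problem \((k,(a,g),u)\) for \(R\) over
  \(\Delta\Cov.\check G\). The element \(g(0)\) gives some
  \(x \in R(a)([k])\). As \(R(a)\) is a proposition, we have a path
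  from \(x\) to \(u\) over \(\partial[k]\), and composition produces
  an extension of \(u\). Lemma~\ref{lem:cells}(1) and \eqref{eq:K} now
  give the map.

  Any two elements \((g_0,w_0)\) and \((g_1,w_1)\) of \(K(a)\) are
  joined by the path
  \[
    j \mapsto \bigl(v \mapsto g_{j(v)}(v),\; w_0 \oplus_j w_1\bigr).
  \]
  An element of \(\Delta G(a)\) gives a point of \(K(a)\), using a
  constant function and the preorder with one class. Evaluation at
  this point is then a homotopy inverse of \(\const\). So the
  proposition that \(\const\) is an equivalence follows from
  \(\Delta G(a)\), and hence from \(R(a)\). This proposition is null
  by Lemma~\ref{lem:closure}, so it holds.
\end{proof}

\begin{lemma}
  \label{lem:Dnull}
  If \(Y\) is null then so is \(DY\).
\end{lemma}
\begin{proof}
  Add \(a : \Delta\Cov\) to the context and omit it from the notation.
  For a context \(\Theta\) over the current one, sections of
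  \((DY)^K\) are sections of \(Y\) over \(\Phi(\Theta.K)\), and
  sections of \(D(Y^K)\) are sections of \(Y\) over
  \((\Phi\Theta).K\). The natural map
  \[
    (\Phi\Theta).K \to \Phi(\Theta.K), \qquad
    ((\theta,w),(g,w')) \mapsto ((\theta,(g,w')),\, w \cdot w')
  \]
  lies over \(\Theta\), so it induces
  \(\lambda : (DY)^K \to D(Y^K)\).

  The maps \(\lambda \circ \const\) and \(D(\const)\) from \(DY\) to
  \(D(Y^K)\) are induced by two natural maps
  \((\Phi\Theta).K \to \Phi\Theta\) over \(\Theta\), with values
  \((\theta, w \cdot w')\) and \((\theta,w)\). They are homotopic by
  Lemma~\ref{lem:maps}(2). By Lemma~\ref{lem:K}, \(D(\const)\) is an
  equivalence and we have a restriction map \((DY)^R \to (DY)^K\). So
  \[
    (DY)^R \to (DY)^K \xrightarrow{\lambda} D(Y^K) \simeq DY
  \]
  is a retraction of \(\const : DY \to (DY)^R\) up to homotopy.
\end{proof}

\subsection{The Model of Sheaves}

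\begin{proposition}
  \label{prop:reflect}
  Sheaves are the modal types of a modality \(\sh\) that preserves
  each \(\univ_i\) and satisfies
  \((\eta x = \eta y) \simeq \sh(x = y)\). Its induction principle can
  be chosen to compute judgmentally on \(\eta x\).
\end{proposition}
\begin{proof}
  By Lemma~\ref{lem:Dnull}, \(D\loc X\) is a sheaf. For a sheaf \(Y\)
  we have
  \[
    (D\loc X \to Y) \simeq (\loc X \to Y) \simeq (X \to Y).
  \]
  Sheaves are closed under dependent sums, so \(D\loc\) is a modality.
  The claim on path types follows from the same claim for \(D\) and
  for \(\loc\).

  Write \(\eta'\) for the unit of \(D\loc\). Define \(\sh X\) to be
  the homotopy pushout of
  \(X \xleftarrow{\id} X \xrightarrow{\eta'} D\loc X\), and let
  \(\eta\) be the left inclusion. This is equivalent to \(D\loc X\)
  under \(X\). Let \(Y\) be a family of sheaves over \(\sh X\) and let
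  \(f : \prod_x Y(\eta x)\). Induction for \(D\loc\) gives a section
  \(g\) over \(D\loc X\), together with paths from \(f(x)\) to
  \(g(\eta' x)\) over the gluing paths. The eliminator of the pushout
  then gives a section \(s\) with \(s(\eta x) \equiv f(x)\).
\end{proof}

\begin{proposition}
  \label{prop:universe}
  The type \(\ush_i\) of sheaves in \(\univ_i\) is a sheaf.
\end{proposition}
\begin{proof}
  By univalence, \(F \mapsto \prod_{r : R(a)}F(r)\) is a retraction of
  \(\const\) up to homotopy. So \(\ush_i\) is null.

  Let \(\mathsf{El}\) be the universal family over \(\ush_i\). Its
  total space is also null. By \eqref{eq:lex},
  \(\widetilde{D}\mathsf{El}\) is the family of fibres of
  \(D(\sum_{X}\mathsf{El}\,X) \to D\ush_i\). This is a map between
  sheaves by Lemma~\ref{lem:Dnull}. So \(\widetilde{D}\mathsf{El}\) is
  a \(V_i\)-small family of sheaves, and is classified by a map
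  \(p : D\ush_i \to \ush_i\). We have
  \(p(\eta X) \simeq DX \simeq X\), so univalence and
  Proposition~\ref{prop:D} show that \(\ush_i\) is \(D\)-modal.
\end{proof}

Following the treatment of null types in \cite[Section 5]{su}, we
define a category with families \(\Sh\). Its contexts are those of
\(\E\). Its types are fibrations equipped with a proof that they are
sheaves, and its terms are sections.

\begin{corollary}
  \label{cor:model}
  \(\Sh\) is a model of univalent type theory with pushouts, and its
  universes \(\ush_i\) are closed under all the type formers. The
  empty type has no closed term.
\end{corollary}
\begin{proof}
  By Lemma~\ref{lem:closure}, dependent products and sums, identity
  types, \(0\), \(1\), \(2\) and \(\N\) are inherited from \(\Et\). So
  are binary coproducts, which are equivalent to sums over \(2\). The
  universes are subtypes of univalent universes, and are types of
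  \(\Sh\) by Proposition~\ref{prop:universe}. Pushouts and
  propositional truncations are obtained by applying \(\sh\) to those
  of \(\Et\). By Proposition~\ref{prop:reflect} they eliminate into
  families of sheaves, computing judgmentally on points and up to a
  path on paths.
\end{proof}

From now on \(\trunc{X}\) denotes the truncation of \(\Sh\). We will
use two consequences of having univalence and pushouts, both due to
Rijke \cite{join}. First, \(n\)-truncations \(\trunc{X}_n\) exist.
Second, call a type \emph{small} if it is equivalent to a type in
\(\ush_0\); by univalence this is a proposition. The \emph{replacement
  theorem} says that a type is small if its identity types are small
and it receives a surjection from a small type.

\subsection{Weakly Contractible Sheaves}

\begin{theorem}
  \label{thm:local}
  Every weakly contractible sheaf is contractible.
\end{theorem}
\begin{proof}
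  We show that every locally extensible sheaf \(X\) over a context
  \(\Gamma\) has a section. By Lemma~\ref{lem:horn} this applies to a
  weakly contractible sheaf and to its family of path types, which
  proves the theorem.

  Suppose first that \(\Gamma = \Delta Z\). Pull \(\check G\) and
  \(K\) back along \(E : Z \to \Cov\). An element of
  \(\Delta Z.\check G\) at \([k]\) is a tuple \((z,r_0,\dots,r_k)\)
  with each \(r_i \in E(z)\). Since \(r_0\) already realizes \(z\),
  these tuples form a partitioned assembly up to isomorphism,
  uniformly in \(k\). By Lemma~\ref{lem:cells}(2) and \eqref{eq:K},
  \(X\) has a section over \(\Delta Z.K\). This is a section of
  \(X^K\) over \(\Delta Z\). As \(X\) is null, Lemma~\ref{lem:K} gives
  a section of \(X\).

  Now let \(\Gamma\) be arbitrary, and let \(Z\) be the assembly of
  boundary problems for \(X\). For \(z = (k,\gamma,u) : \Delta Z\)
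  consider the restriction map
  \[
    \prod_{t : \y[k]} X(\gamma t) \longrightarrow
    \prod_{t : \partial[k]} X(\gamma t).
  \]
  Both sides are sheaves by Lemma~\ref{lem:closure}. The strict fibres
  of this map form a fibration: we compose pointwise in \(t\), adding
  the cofibrant proposition \(t \in \partial[k]\) to the side
  condition. Hence they are equivalent to the homotopy fibres, and are
  sheaves. Let \(F(z)\) be the strict fibre over \(u\). Its vertices
  are the extensions of \(u\).

  An extension problem for \(F(z)\) over a sieve \(\psi\) on \(d\) is
  the same as an extension problem for \(X\) over the decidable sieve
  \((\psi \times \y[k]) \cup (\y d \times \partial[k])\) on
  \(d \times [k]\). So \(F\) is locally extensible, and by the first
  case it has a section over \(\Delta Z\). On vertices this section
  chooses an extension for every boundary problem. By
  Lemma~\ref{lem:cells}(1), \(DX\) has a section over \(\Gamma\). As
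  \(X\) is \(D\)-modal, so does \(X\).
\end{proof}

We can apply the theorem in a context extended by its hypothesis, so
it also holds as an internal implication.

\begin{corollary}
  \label{cor:vertex}
  For a sheaf \(X\) over \(\Gamma\) we have
  \(\trunc{X} \simeq \supp X\). Thus \(\trunc{X}\) has a section if
  and only if \(X_0 \to \Gamma_0\) is surjective in the logic of
  \(\Asm\).
\end{corollary}
\begin{proof}
  Since \(\supp X\) is a proposition and a sheaf, we have a map
  \(\trunc{X} \to \supp X\). Conversely, assume \(\supp X\). Then
  \(\trunc{X}\) is a proposition whose support holds. The same is then
  true of its path types, so it is weakly contractible by induction.
  Theorem~\ref{thm:local} shows that it holds. The last claim is
  Lemma~\ref{lem:supp}.
\end{proof}

\begin{corollary}
  \label{cor:resize}
  In \(\Sh\) every proposition is small, and Whitehead's principle
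  holds: a type that is \(n\)-connected for all \(n\) is contractible.
\end{corollary}
\begin{proof}
  A proposition \(P\) is equivalent to \(\supp P\), which is
  \(V_0\)-small. A type is \((n+1)\)-connected if and only if it is
  merely inhabited and its path types are \(n\)-connected. So by
  Corollary~\ref{cor:vertex}, \(C_n(X)\) says that \(X\) is
  \((n-2)\)-connected, and Theorem~\ref{thm:local} applies.
\end{proof}

A modality is determined by the types that it makes contractible
\cite{rss}. The next result therefore describes \(\sh\) without
reference to \(R\) or \(D\).

\begin{corollary}
  \label{cor:canonical}
  For any fibration \(X\), the sheaf \(\sh X\) is contractible if and
  only if \(X\) is weakly contractible.
\end{corollary}
\begin{proof}
  By Theorem~\ref{thm:local} it suffices to show
  \(C_n(X) \leftrightarrow C_n(\sh X)\), which we do by induction on
  \(n\). Strict propositions are sheaves. Hence
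  \(\supp X \leftrightarrow \supp \sh X\), and
  \(\prod_{u,v : \sh X}C_n(u = v)\) is equivalent to
  \(\prod_{x,y : X}C_n(\eta x = \eta y)\). Now use
  \((\eta x = \eta y) \simeq \sh(x = y)\).
\end{proof}

\section{Choice Principles in Sheaves}

We call a type \(P\) of \(\Sh\) \emph{projective} if
\(\prod_{p : P}\trunc{Y(p)} \to \trunc{\prod_{p : P}Y(p)}\) for every
family \(Y\), in any universe and of any truncation level.

\begin{lemma}
  \label{lem:proj}
  If \(P\) is a family of partitioned assemblies over \(Z\), then
  \(\Delta P\) is a family of projective sets over \(\Delta Z\).
\end{lemma}
\begin{proof}
  We apply Corollary~\ref{cor:vertex} in the context of
  \(z : \Delta Z\), \(Y : \Delta P(z) \to \ush_j\) and
  \(h : \prod_p\trunc{Y(p)}\). At a vertex \((z,Y,h)\) of this
  context, \(h\) shows that \(Y(p)_0\) is inhabited for each
  \(p : P(z)\). By (A1) the assembly \(\prod_{p : P(z)}Y(p)_0\) is
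  inhabited. It is the assembly of vertices of \(\prod_p Y(p)\).
\end{proof}

\begin{theorem}
  \label{thm:choice}
  \(\Sh\) satisfies the presentation axiom: for every \(X : \ush_i\)
  there merely exists a surjection onto \(X\) from a projective set in
  \(\ush_i\). It satisfies countable and dependent choice for
  arbitrary types.
\end{theorem}
\begin{proof}
  By Corollary~\ref{cor:vertex} it suffices to construct the
  surjection over \(\Delta Z\), where \(Z = (\ush_i)_0\). For
  \(X \in Z\), let \(P(X)\) be the partitioned cover of the assembly
  \(X_0\). Then \(\Delta P(X)\) is a projective set by
  Lemma~\ref{lem:proj}, and \(\Delta P(X) \to X\) is surjective by
  Corollary~\ref{cor:vertex}.

  Countable choice is Lemma~\ref{lem:proj} for the partitioned
  assembly of natural numbers. For dependent choice, suppose that
  \(\prod_{x : X}\trunc{\sum_{y : X}Q(x,y)}\) and \(x_0 : X\). Take a
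  surjection \(e : P \to X\) with \(P\) projective. There merely exist
  \(p_0\) over \(x_0\) and, by projectivity, a map \(g : P \to P\)
  with \(\prod_p Q(e(p),e(g(p)))\). The sequence \(e(g^n(p_0))\) is as
  required.
\end{proof}

The following consequence of countable choice is the type theoretic
form of an argument known for \(\infty\)-toposes; see Anel and Barton
\cite{ab}.

\begin{corollary}
  \label{cor:postnikov}
  In \(\Sh\), the map \(X \to \lim_n\trunc{X}_n\) is an equivalence.
\end{corollary}
\begin{proof}
  Call a tower \((F_n)\) \emph{good} if for each \(m\), all but
  finitely many \(F_n\) are \(m\)-connected. Each fibre of our map is
  the limit of a good tower, formed by fibres of the maps
  \(X \to \trunc{X}_n\).

  The limit of a good tower is merely inhabited. Indeed, after
  discarding finitely many terms they are all connected, and countable
  choice gives first points and then paths making them compatible. The
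  path types of the limit are limits of towers of path types, which
  are again good. By induction on \(m\), the limit of every good tower
  is \(m\)-connected. By Whitehead's principle it is contractible.
\end{proof}

\section{An Impredicative Universe}

Let \(\nabla 2\) be the assembly with two elements that have one and
the same realizer, and put \(J = \Delta\nabla 2\). By
Lemma~\ref{lem:proj}, \(J\) is a projective set.

\begin{definition}
  A type \(X\) of \(\Sh\) is \emph{h-modest} if
  \(\const : X \to X^J\) is an equivalence.
\end{definition}

Among sets these are the discrete objects of \cite{hrr}. Being defined
by a nullity condition, h-modest types are closed under dependent
sums, identity types and arbitrary dependent products. Propositions
are h-modest because \(J\) has a point. The types \(\N\) and \(2\) are
h-modest because distinct numbers have distinct realizers.

\begin{proposition}
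  \label{prop:small}
  Every h-modest type, in any universe \(\ush_i\), is small.
\end{proposition}
\begin{proof}
  We first show that an h-modest type merely receives a surjection
  from a type in \(\ush_0\). By Corollary~\ref{cor:vertex} we may work
  over \(\Delta Z\), where \(Z\) is the assembly of vertices of the
  type of h-modest types in \(\ush_i\). Write \(X(z)\) for the
  universal family. Let \(P(z) \subseteq \pca\) be the set of
  realizers of elements of \(X(z)_0\), regarded as a partitioned
  assembly. It is \(V_0\)-small. For \(r \in P(z)\) choose an element
  \(x_{z,r}\) realized by \(r\). This choice is tracked, so it gives a
  map \(\Delta P(z) \to X(z)\).

  We check surjectivity on vertices. Suppose we are given realizers
  \(e\) of \(z\) and \(r\) of \(x \in X(z)_0\). The function
  \(\nabla 2 \to X(z)_0\) with values \(x_{z,r}\) and \(x\) is tracked
  by a code for the constant function \(r\). It is therefore a vertex
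  of \(X(z)^J\), with a realizer computed from \(r\). The proof that
  \(X(z)\) is h-modest turns it into a path from \(x_{z,r}\) to \(x\),
  with a realizer computed from \(e\) and \(r\). This is what
  Corollary~\ref{cor:vertex} requires.

  We now argue in \(\Sh\), and prove by induction on \(n \geq -2\)
  that \(\trunc{X}_n\) is small for all h-modest \(X : \ush_i\). The
  base case is trivial. The identity types of \(\trunc{X}_{n+1}\) are
  merely of the form \(\trunc{x = y}_n\), so they are small by
  induction. Also \(\trunc{X}_{n+1}\) merely receives a surjection
  from a small type. It is small by the replacement theorem. Finally,
  \(X \simeq \lim_n\trunc{X}_n\) by Corollary~\ref{cor:postnikov}, and
  the limit of a tower of small types is small.
\end{proof}

To treat pushouts we use W\"arn's zigzag construction
\cite[Section 3]{warn}, which is valid in homotopy type theory. Let
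\(O\) be the pushout of \(B \leftarrow A \to C\), and let \(b : B\).
Start with the span \(1 \leftarrow 0 \to 0\), mapped to the given span
by \(b\). W\"arn defines a sequence of spans over the given one, each
obtained from its predecessor by one pullback, along \(A \to B\) or
\(A \to C\), and one pushout. He proves that the colimits of their
left and right ends are \(1 \times_O B\) and \(1 \times_O C\).

\begin{proposition}
  \label{prop:pushout}
  Pushouts of h-modest types are h-modest.
\end{proposition}
\begin{proof}
  Let \(H_m\) be the class of types \(X\) for which
  \(\const : X \to X^J\) is \((m-2)\)-connected. By Whitehead's
  principle the h-modest types are the intersection of the decreasing
  classes \(H_m\). All types lie in \(H_0\). The action of \(\const\)
  on paths is \(\const : (x = y) \to (x = y)^J\). So
  \(X \in H_{m+1}\) if and only if every map \(J \to X\) is merely
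  constant and all path types of \(X\) lie in \(H_m\). It follows by
  induction that each \(H_m\) is closed under dependent sums.

  We prove by induction on \(m\) that \(H_m\) is closed under
  pushouts. Assume this for \(m\). Then \(H_m\) is also closed under
  sequential colimits, since these are pushouts of sums over \(\N\)
  and \(2\). Let \(A, B, C \in H_{m+1}\), with pushout \(O\). As \(J\)
  is projective, a map \(J \to O\) merely lifts to \(B + C\), so it is
  merely constant.

  Path types of \(B\) and \(C\) lie in \(H_m\). Hence so do all the
  types in the zigzag construction, their colimits, and the fibres of
  these colimits over \(B\) and \(C\). These fibres are the path types
  of \(O\) from \(b\) to points of \(B + C\). By symmetry and the
  surjectivity of \(B + C \to O\), all path types of \(O\) lie in
  \(H_m\). So \(O \in H_{m+1}\).
\end{proof}

\begin{theorem}
  \label{thm:impred}
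  The type \(\mathcal M : \ush_1\) of h-modest types in \(\ush_0\) is
  a univalent universe. It contains \(0\), \(1\) and \(\N\), and is
  closed under dependent sums, identity types and pushouts. Every
  proposition is equivalent to a member of \(\mathcal M\), and so is
  \(\prod_{x : X}F(x)\) for any type \(X\) and any
  \(F : X \to \mathcal M\).
\end{theorem}
\begin{proof}
  It is a subtype of a univalent universe. The rest follows from the
  closure properties of h-modest types and
  Propositions~\ref{prop:small} and \ref{prop:pushout}.
\end{proof}

In particular \(\mathcal M\) contains all spheres, so there is no
bound on the truncation levels of its members.

\section{Church's Thesis in Sheaves}

Let \(\mathbf{Set}(\Sh)\) be the category of closed \(0\)-types of
\(\Sh\) and homotopy classes of maps. By \cite[Section 10.1]{hott} it
is exact, with the surjections as regular epimorphisms. Since resizing
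holds, it is a topos. Its exponentials are function types, its
subobject classifier is the type of propositions in \(\ush_0\), and
its natural number object is \(\N\).

\begin{theorem}
  \label{thm:eff}
  \(\mathbf{Set}(\Sh)\) is equivalent to \(\RT(\pca)\).
\end{theorem}
\begin{proof}
  An exact category is the exact completion of any full subcategory
  that is closed under finite limits, consists of projectives, and
  contains a cover of each object \cite{cv}. By (A3) it suffices to
  show that \(\Delta\) embeds the partitioned assemblies as such a
  subcategory.

  Paths in constant presheaves are constant. So \(\Delta\) is full and
  faithful into \(\mathbf{Set}(\Sh)\) and preserves finite limits.
  Consider a surjection onto \(\Delta P\), with \(P\) partitioned. By
  Corollary~\ref{cor:vertex} its family of fibres has inhabited
  assemblies of vertices. By (A1) it has a section on vertices, and
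  hence a section over \(\Delta P\). Thus \(\Delta P\) is projective.
  Finally, for a closed \(0\)-type \(X\), let \(P\) be the partitioned
  cover of \(X_0\). Then \(\Delta P \to X\) is surjective by
  Corollary~\ref{cor:vertex}.
\end{proof}

We interpret higher order arithmetic in type theory by reading
formulas as propositions, with \(\lor\) and \(\exists\) truncated. In
\(\Sh\) this is the internal logic of the topos
\(\mathbf{Set}(\Sh)\). We can now collect our results.

\begin{theorem}
  \label{thm:main}
  For every nontrivial partial combinatory algebra \(\pca\) there is a
  model of univalent type theory with pushouts that has the following
  properties.
  \begin{enumerate}
  \item Its closed sets form the topos \(\RT(\pca)\). A sentence of
    higher order arithmetic holds in the model if and only if it holds
    in \(\RT(\pca)\).
  \item Propositional resizing holds.
  \item The presentation axiom, dependent choice and countable choice
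    hold.
  \item Whitehead's principle holds, and every type is the limit of
    its truncations.
  \item There is a univalent universe that contains \(\N\), is closed
    under dependent sums, identity types and pushouts, and up to
    equivalence contains all propositions and is closed under products
    indexed by arbitrary types.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Take \(\Sh\), and apply Corollaries~\ref{cor:model},
  \ref{cor:resize} and \ref{cor:postnikov} and
  Theorems~\ref{thm:choice}, \ref{thm:impred} and \ref{thm:eff}. For
  the second part of (1), an equivalence of toposes preserves the
  natural number object, exponentials and subobject classifier, and
  hence the truth of such sentences.
\end{proof}

By \emph{extended Church's thesis} we mean the statement that for all
\(\neg\neg\)-stable \(S \subseteq \N\) and all
\(Q \subseteq \N \times \N\),
\[
  \bigl(\forall_{x \in S}\exists_{y}\,Q(x,y)\bigr) \to
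  \exists_{e}\forall_{x \in S}\exists_{z}\,T(e,x,z) \land Q(x,U(z)).
\]
Church's thesis is the case where \(S = \N\) and \(Q\) is the graph of
a function.

\begin{corollary}
  Martin-L\"of type theory with univalent universes, propositional
  truncation and pushouts is consistent with the conjunction of the
  following.
  \begin{enumerate}
  \item Extended Church's thesis and Markov's principle.
  \item Brouwer's continuity principle and the uniformity principle.
  \item The principles (2)--(5) of Theorem~\ref{thm:main}.
  \end{enumerate}
\end{corollary}
\begin{proof}
  Let \(\pca\) be Kleene's first algebra, so that \(\RT(\pca)\) is the
  effective topos. The statements in (1) and (2) are sentences of
  higher order arithmetic that hold there \cite[Chapter 3]{vanoosten}.
  So everything listed holds in \(\Sh\), where the empty type has no
  closed term.
\end{proof}

\section{Conclusion and Further Work}

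Theorem~\ref{thm:main} settles the questions in \cite{su} about
countable choice and about a natural model whose sets are the
effective topos, and it does so in a model that also satisfies the
extended thesis. We mention three things that it does not do.

First, impredicativity and resizing hold as axioms: a large product is
equivalent to a member of \(\mathcal M\). We do not obtain judgmental
\(\beta\) and \(\eta\) rules for these products, as Uemura does for
his universe. We leave open whether such rules, for a universe
containing the spheres, are compatible with the other principles.

Second, the higher inductive types that we have constructed are
pushouts, truncations and those definable from them. We have not
treated a general scheme of recursive higher inductive types.

Third, we expect that the truncated types of \(\Sh\) present the
\(\infty\)-categories of \cite{aab,maruyama2}, but we have only proved
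agreement for sets. A universal property of the whole of \(\Sh\) would
be of interest. Corollaries~\ref{cor:canonical} and
\ref{cor:postnikov} suggest a Postnikov completion internal to the
effective topos.

\begin{thebibliography}{99}

\bibitem{ab} M. Anel and R. Barton. Choice axioms and Postnikov
  completeness. arXiv:2403.19772, 2024.

\bibitem{aab} S. Awodey, joint work with M. Anel and R. Barton. A
  higher effective topos. Talk at Category Theory 2025, Brno.

\bibitem{ae} S. Awodey and J. Emmenegger. Toward the effective
  2-topos. \emph{Math. Struct. Comput. Sci.}, 2025.

\bibitem{vandenberg} B. van den Berg. Univalent polymorphism.
  \emph{Ann. Pure Appl. Logic} 171(6):102793, 2020.

\bibitem{cv} A. Carboni and E. M. Vitale. Regular and exact
  completions. \emph{J. Pure Appl. Algebra} 125:79--116, 1998.

\bibitem{chs} T. Coquand, J. H\"ofer and C. Sattler. Constructive
  higher sheaf models with applications to synthetic mathematics.
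  LICS 2026. arXiv:2605.15126.

\bibitem{chm} T. Coquand, S. Huber and A. M\"ortberg. On higher
  inductive types in cubical type theory. LICS 2018.

\bibitem{crs} T. Coquand, F. Ruch and C. Sattler. Constructive sheaf
  models of type theory. \emph{Math. Struct. Comput. Sci.}
  31(9):979--1002, 2021.

\bibitem{hyland} J. M. E. Hyland. The effective topos. In \emph{The
    L.~E.~J. Brouwer Centenary Symposium}, North-Holland, 1982.

\bibitem{hrr} J. M. E. Hyland, E. P. Robinson and G. Rosolini. The
  discrete objects in the effective topos. \emph{Proc. London Math.
    Soc.} 60:1--36, 1990.

\bibitem{lops} D. R. Licata, I. Orton, A. M. Pitts and B. Spitters.
  Internal universes in models of homotopy type theory. FSCD 2018.

\bibitem{maruyama1} Y. Maruyama. Higher tripos theory.
  arXiv:2610.27163, 2026.

\bibitem{maruyama2} Y. Maruyama. Higher realizability toposes.
  arXiv:2611.29832, 2026.

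\bibitem{vanoosten} J. van Oosten. \emph{Realizability: An
    Introduction to its Categorical Side}. Elsevier, 2008.

\bibitem{op} I. Orton and A. M. Pitts. Axioms for modelling cubical
  type theory in a topos. \emph{Log. Methods Comput. Sci.} 14(4), 2018.

\bibitem{join} E. Rijke. The join construction. arXiv:1701.07538, 2017.

\bibitem{rss} E. Rijke, M. Shulman and B. Spitters. Modalities in
  homotopy type theory. \emph{Log. Methods Comput. Sci.} 16(1), 2020.

\bibitem{rr} E. Robinson and G. Rosolini. Colimit completions and the
  effective topos. \emph{J. Symbolic Logic} 55:678--699, 1990.

\bibitem{sattler} C. Sattler. A constructive \(\infty\)-groupoid model
  of homotopy type theory. Talk at TYPES 2025.

\bibitem{swanchoice} A. W. Swan. Choice, collection and covering in
  cubical sets. HoTTEST seminar talk, 2019.

\bibitem{swannegneg} A. W. Swan. Double negation stable h-propositions
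  in cubical sets. \emph{Log. Methods Comput. Sci.} 22(4), 2026.
  arXiv:2209.15035.

\bibitem{su} A. W. Swan and T. Uemura. On Church's thesis in cubical
  assemblies. arXiv:1905.03014, 2019.

\bibitem{uemura} T. Uemura. Cubical assemblies, a univalent and
  impredicative universe and a failure of propositional resizing.
  TYPES 2018. arXiv:1803.06649.

\bibitem{hott} The Univalent Foundations Program. \emph{Homotopy Type
    Theory: Univalent Foundations of Mathematics}. Institute for
  Advanced Study, 2013.

\bibitem{warn} D. W\"arn. Path spaces of pushouts. arXiv:2402.12339,
  2024.

\end{thebibliography}

\end{document}
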